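\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\bold}[1]{\medskip \noindent {\bf #1 }\nopagebreak}
\newcommand{\e}{\varepsilon}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fh}{\mathfrak{h}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Ann}{Ann}

\title[Cylinder degenerations and a Lefschetz theorem]{Cylinder degenerations and a Lefschetz theorem for the boundary of an affine invariant submanifold}
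\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

\bold{Motivation and main result.} Let $\cM$ be an affine invariant submanifold of complex dimension $d$ in a stratum of translation surfaces. These submanifolds are exactly the $GL^+(2,\bR)$ orbit closures \cite{EM,EMM}, and they are algebraic \cite{Fi}. Inductive arguments about $\cM$ usually pass to its boundary $\partial\cM$ in the ``what you see is what you get'' (WYSIWYG) partial compactification. Points of $\partial\cM$ are translation surfaces of finite area, possibly disconnected.

Mirzakhani and Wright \cite{MW} proved that the connected surfaces in $\partial\cM$ form a finite union of affine invariant submanifolds $\cN$, whose tangent spaces are given by
\begin{equation}\label{E:MW}
T\cN=T\cM\cap\Ann(V),
\end{equation}
where $V$ is the space of vanishing cycles. Chen and Wright \cite{CW} removed the connectivity assumption. We call these $\cN$ the components of $\partial\cM$.

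Formula \eqref{E:MW} describes a component once a degenerating sequence has been given. It does not say which $V$ occur, how large the components are, or how they fit together. In practice degenerations are produced by collapsing cylinders, although a general degenerating sequence can be far wilder \cite[Section 3]{MW}. We show that collapsing cylinders produces every component.

\begin{thm}[Main Theorem, short form]\label{T:intro}
The boundary $\partial\cM$ is the union of the closures of finitely many components of dimension exactly $d-1$. Each of these is reached from a horizontally periodic surface in $\cM$ by changing the heights of the cylinders in a single equivalence class, and its tangent space is the kernel in $T\cM$ of a single saddle connection.

A component of codimension $c$ is reached in the same way using at most $c$ equivalence classes. It is also the last term of a chain of components whose dimensions drop by one at each step.
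\end{thm}

Disconnected limits are allowed throughout. In higher codimension one equivalence class does not always suffice, see Section \ref{SS:oneclass}.

Theorem \ref{T:intro} says that $\partial\cM$ has the dimension of a divisor, even though the WYSIWYG space discards every shrinking subsurface and is in general not an analytic space \cite{CW}. Our second result says that, topologically, the boundary of a compactification behaves like an \emph{ample} divisor. Write $\bP\cM=\cM/\bC^*$. We separate self-crossings and pass to a finite cover, so that $\bP\cM$ is a manifold of complex dimension $d-1$.

\begin{thm}[Lefschetz Theorem]\label{T:Lef}
For every local system $A$ on $\bP\cM$,
$$H_k(\bP\cM;A)=0\quad\text{for all } k>d-1.$$
Consequently, for any compact Hausdorff space $\overline{\bP\cM}$ containing $\bP\cM$ as an open subset, restriction from $\overline{\bP\cM}$ to $\overline{\bP\cM}\setminus\bP\cM$ is an isomorphism on \v{C}ech cohomology in degrees less than $d-2$, and is injective in degree $d-2$.
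\end{thm}

\bold{Applications.} The full WYSIWYG compactification of \cite{CW} also allows simple poles, and is compact after projectivizing.

\begin{cor}\label{C:full}
The boundary of $\bP\cM$ in the full WYSIWYG compactification has pure codimension one. If $d\geq3$ it is connected, $\bP\cM$ has exactly one end, and every connected neighborhood of this end carries all of $\pi_1(\bP\cM)$.
\end{cor}

The condition $d\geq 3$ excludes only Teichm\"uller curves, which can have many cusps.

To our knowledge Theorem \ref{T:Lef} is new even for strata. In that case it implies Harer's upper bound $4g-5$ for the virtual cohomological dimension of the mapping class group \cite{Ha}. Since Harer's bound is attained, the range in Theorem \ref{T:Lef} cannot be improved in any genus $g\geq2$, see Remark \ref{R:Harer}.

\bold{Idea of proof and additional results.} We take \eqref{E:MW} as input, and first describe $\cM$ in the directions normal to the boundary. Cut a surface close to a boundary point $X$ into zippered rectangles. Some rectangles approximate those of $X$. The others are thin, and each of them contains one vanishing saddle connection. This gives a polyhedral chart for the closure of $\cM$ at $X$, whose faces are boundary components (Theorem \ref{T:chart}). The statements about dimension follow from the face structure of a cone.

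To find cylinders, we move $X$ within its component to a horizontally periodic surface with as few cylinders as possible. Minimality lets us open up the vanishing saddle connections vertically while the old cylinders stay horizontal. A theorem of Smillie and Weiss then supplies further cylinders that cross the vanishing saddle connections, and we flatten the rest of the surface.

For Theorem \ref{T:Lef} we use a second rectangle decomposition, this time a canonical one. It divides a space homotopy equivalent to $\cM$ into pieces on which the imaginary parts of the periods vary freely in a convex open subset of $\bR^d$. This forces compactly supported cohomology to vanish below degree $d$.

\bold{Notes and references.} The multicomponent case of \eqref{E:MW} was conditional in \cite{MW} on an extension of \cite{EM,EMM} to products of strata, which has since been obtained by Brown, Eskin, Filip and Rodriguez Hertz \cite{BEFR}. Benirschke \cite{Be} and Benirschke, Dozier and Grushevsky \cite{BDG} describe the closure of $\cM$ in the multi-scale compactification. There the boundary is automatically a divisor, but the map to the WYSIWYG space can contract its components to sets of large codimension. Apisa and Wright \cite{AW} developed the general theory of cylinder degenerations, and Theorem \ref{T:intro} is a converse to their construction. We do not claim that our cylinders are generic in their sense.

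That strata have one end is due to Boissy \cite{Bo}, see also \cite{DGL}. Theorem \ref{T:Lef} would follow from the Andreotti--Frankel theorem if $\bP\cM$ were an affine variety. Chen asked whether it is, and proved this in several cases, including the nonvarying strata \cite{Ch1,Ch2}. The question is open even for strata \cite{CY}, and we do not settle it. For strata in genus $g$, Mondello's bound on the Dolbeault cohomological dimension \cite{Mo} gives vanishing of complex cohomology above degree $d-1+g$.

Zippered rectangles are due to Veech \cite{Ve}. The convexity of the set of periods compatible with a fixed foliation is studied by Minsky and Weiss \cite{MiW}. Our thin rectangles are finite versions of the horizontal strips of a meromorphic differential, as used in \cite{HKK}. The use of \cite{SW} to produce disjoint cylinders follows \cite{Wr} and \cite[Section 5]{MW}.

\bold{Organization.} Section \ref{S:statement} states the results precisely and derives those that follow directly from the charts. Section \ref{S:examples} gives two examples. Section \ref{S:cyl} constructs the cylinder degenerations, and Section \ref{S:Lef} proves the Lefschetz Theorem. The construction of the charts is deferred to Section \ref{S:basic}.

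\section{Boundary components and statement of main result}\label{S:statement}

\subsection{The partial compactification}
We write $X$ for a translation surface $(X,\omega,\Sigma)$, possibly disconnected. The marked set $\Sigma$ contains the zeros of $\omega$ and meets every component. Strata are replaced, without comment, by finite covers that are manifolds on which $\bC^*$ acts freely. An affine invariant submanifold is regarded as a connected manifold with a proper immersion into a stratum, so it has a well defined tangent space $T=T_\bR\otimes\bC\subset H^1(X,\Sigma;\bC)$ at each point. By properness, a path in the stratum that starts in the submanifold and whose periods stay in $T$ remains in the submanifold.

We recall some facts from \cite[Section 2]{MW}. A sequence $X_n$ converges to $X$ if there are neighborhoods $U_n$ shrinking to $\Sigma$ and embeddings $g_n:X\setminus U_n\to X_n\setminus\Sigma_n$ such that $g_n^*\omega_n-\omega\to0$ uniformly, and the injectivity radius tends to zero uniformly off the image of $g_n$. There are then collapse maps $f_n$ from $X_n$ to $X$ (with some points of $\Sigma$ identified), which invert $g_n$ away from $\Sigma$. The space of vanishing cycles is
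$$V_n=\ker\big(H_1(X_n,\Sigma_n)\to H_1(X,\Sigma)\big),$$
and $f_n^*$ identifies $H^1(X,\Sigma;\bC)$ with $\Ann(V_n)$. If $\xi\in H^1(X,\Sigma;\bC)$ is small, then $X_n+\xi$ is defined for large $n$ and converges to $X+\xi$ \cite[Proposition 2.6]{MW}.

\begin{defn}
Let $\cM$ and $\cN$ be affine invariant submanifolds. A sequence $X_n\in\cM$ \emph{approaches} $X\in\cN$ if $X_n\to X$ and
$$T_X\cN=T_{X_n}\cM\cap\Ann(V_n)\quad\text{for all }n.$$
If $\cN$ lies in a boundary stratum and some point of $\cN$ is approached, we call $\cN$ a \emph{component} of $\partial\cM$. Its codimension is $\dim\cM-\dim\cN$.
\end{defn}

One component may be contained in another.

\begin{lem}\label{L:continue}
Let $\cM$ and $\cN$ consist of possibly disconnected surfaces. If one point of $\cN$ is approached from $\cM$, then every point is.
\end{lem}

\begin{proof}
If $X_n$ approaches $X$ and $\xi\in T_X\cN$ is small, then $X_n+\xi$ approaches $X+\xi$. So the set of approached points is open. Suppose approached points $X^k$ converge to $X$ in $\cN$. Choose a sufficiently late term of a sequence approaching each $X^k$. Composing its map $g_n$ with a nearly isometric map from $X$ to $X^k$ shows that these terms converge to $X$, with the same vanishing cycles. Hence they approach $X$, and the set is also closed.
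\end{proof}

From now on $\cM$ consists of connected surfaces and has dimension $d$. We use the following form of \cite[Theorem 2.9]{MW} and \cite[Theorems 1.2 and 1.3, Corollary 7.10]{CW}.

\begin{thm}[Mirzakhani--Wright, Chen--Wright]\label{T:CW}
The part of $\partial\cM$ in each boundary stratum is an algebraic variety, and the following hold.
\begin{enumerate}
\item Every sequence in $\cM$ converging to a point of $\partial\cM$ has a subsequence that approaches a point of some component.
\item Every component is a product $\cN^1\times\cdots\times\cN^l$ of prime factors. Locally in a prime factor, the absolute periods of any one connected component of the surface determine those of the others.
\end{enumerate}
\end{thm}

In \cite{CW}, the first statement is phrased using some branch of $\cM$ at $X_n$. Moving $X_n$ slightly off the self-crossing locus shows that it holds for any given branch.

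\subsection{Statement of results}
We begin with the local description. Here a half-plane is an open half-plane in $\bC$ bounded by a line through $0$.

\begin{thm}[Polyhedral charts]\label{T:chart}
Let $X_n\in\cM$ approach a point $X$ of a component $\cN$. Let $\fh$ be a half-plane whose boundary is not parallel to any saddle connection on $X$ or on any $X_n$. Fix any sufficiently large $n$ and put $T=T_{X_n}\cM$.

There is a finite set $E$ of saddle connections on $X_n$, with holonomies in $\fh$ and spanning $V_n$, a convex neighborhood $O$ of $0$ in $T$, and a continuous map
$$\{\eta\in O:\ \eta(e)\in\fh\cup\{0\}\text{ for all }e\in E\}\longrightarrow\cM\cup\partial\cM,$$
written $\eta\mapsto X+\eta$, with the following properties. Put $E(\eta)=\{e\in E:\eta(e)=0\}$.
\begin{enumerate}
\item $X+0=X$, and $X+\eta$ has periods $[\omega]+\eta$.
\item If $E(\eta)=\emptyset$, then $X+\eta$ lies in $\cM$ and is joined to $X_n$ by a linear path in $\cM$. Every $e\in E$ is a saddle connection on it.
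\item For nonempty $E'\subset E$, the $\eta$ with $E(\eta)=E'$, if there are any, parameterize an open subset of a component with tangent space $T\cap\Ann(E')$.
\item If $\eta_k\to\eta$ and $E(\eta_k)=E''$ for all $k$, then the vanishing cycles of $X+\eta_k\to X+\eta$ are spanned by $E(\eta)\setminus E''$.
\end{enumerate}
\end{thm}

We call this data a \emph{chart} at $X$. All but countably many half-planes are allowed, and by Lemma \ref{L:continue} there are charts at every point of $\cN$. To a chart we associate the polyhedral cone
$$K=\{\xi\in T_\bR:\ \xi(e)\geq0\text{ for all }e\in E\}.$$
Let $K^\circ$ be the subset where all the inequalities are strict. It is nonempty, because a suitable real combination of $\Re[\omega_n]$ and $\Im[\omega_n]$ is positive on $E$. The largest linear subspace of $K$ is the real part of $T\cap\Ann(E)=T_X\cN$. The surface $X+z\xi$ is defined for $z\in\fh$ and all sufficiently small $\xi\in K$.

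Recall that two cylinders are $\cM$-parallel if their core curves are proportional as linear functionals on $T\cM$. Equivalence classes of cylinders are taken with respect to this relation.

\begin{thm}[Main Theorem]\label{T:main}
Let $\cN$ be a component of $\partial\cM$ of codimension $c$.
\begin{enumerate}
\item There is a chain $\cM=\cN_0,\cN_1,\ldots,\cN_c=\cN$ in which, for $j\geq1$, $\cN_j$ is a component of codimension $j$ contained in the closure of $\cN_{j-1}$.
\item Every point of $\cN$ is approached along a linear path in $\cM$ on which the real periods are constant and the vanishing cycles are spanned by vertical saddle connections.
\item For some point of $\cN$, this path can be chosen to consist of horizontally periodic surfaces, and to change only the heights of cylinders belonging to at most $c$ equivalence classes.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of the first two parts]
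Take a chart at $X\in\cN$ with $i\in\fh$. For $\xi\in K^\circ$, the path $X+it\xi$ with $t\to0^+$ proves (2).

Modulo its largest linear subspace, $K$ is a pointed polyhedral cone of dimension $c$. So it has a flag of faces $K=F_0\supset\cdots\supset F_c$ with $F_j$ of codimension $j$. Let $E_j$ be the set of $e\in E$ that vanish on $F_j$. The span of $F_j$ is $T_\bR\cap\Ann(E_j)$, and $E(i\xi)=E_j$ for $\xi$ in the relative interior of $F_j$. By Theorem \ref{T:chart}(3), for $j\geq 1$ these surfaces $X+i\xi$ lie in a component $\cN_j$ of dimension $d-j$, and $\cN_c=\cN$.

Let $\xi$ tend from the relative interior of $F_{j-1}$ to that of $F_j$. By Theorem \ref{T:chart}(4), we get a sequence in $\cN_{j-1}$ approaching a point of $\cN_j$. Lemma \ref{L:continue} now gives (1).
\end{proof}

The third part is proved in Section \ref{S:cyl}.

\subsection{A few consequences}\label{SS:cons}

\begin{proof}[Proof of Theorem \ref{T:intro}]
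Components cover $\partial\cM$ by Theorem \ref{T:CW}. They have codimension at least one, since $E$ is nonempty and each $e\in E$ is a nonzero functional on $T$. Those of codimension one are therefore irreducible components of finitely many algebraic varieties, so there are finitely many of them. In codimension one, $T\cap\Ann(E)=T\cap\Ann(e)$ for any $e\in E$. The rest is Theorem \ref{T:main}.
\end{proof}

\begin{proof}[Proof of the first sentence of Corollary \ref{C:full}]
The closure of $\cM$ in the multi-scale compactification maps continuously onto its closure in the full WYSIWYG space, by keeping the top level. The multi-scale boundary of $\cM$ has pure dimension $d-1$. By \cite[Theorem 1.5]{BDG}, a general point of any of its irreducible components has either two levels and no horizontal nodes, or only one level.

In the first case the image has finite area, so by Theorem \ref{T:intro} it lies in the closure of a component of dimension $d-1$. In the second case the map forgets only finitely much data, so the image itself has dimension $d-1$. Thus the full boundary is a finite union of closures of varieties of dimension $d-1$.
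\end{proof}

\section{Examples}\label{S:examples}

These examples show that two natural strengthenings of Theorem \ref{T:main}(3) are false.

\subsection{Not every boundary point is a limit of collapsing cylinders}
Glue two tori along a vertical slit of length $t$ and let $t\to0$. This reaches every point of the codimension one component $\cH(0)\times\cH(0)$ of $\partial\cH(1,1)$. If both tori are horizontally periodic, the path collapses the horizontal cylinder that crosses the slit.

On the other hand, if collapsing parallel cylinders produces two tori, then each torus contains a saddle connection in the direction of those cylinders. So a pair of tori with no common periodic direction does not arise in this way.

\subsection{One equivalence class is not always enough}\label{SS:oneclass}
Let $\cM\subset\cH(2,2,2)$ be the locus of hyperelliptic surfaces whose three zeros are Weierstrass points. Its tangent space maps isomorphically to absolute cohomology.

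Take a torus, cut short slits centered at three $2$-torsion points, and glue a small cylinder into each slit. The involution $-1$ extends, with ten fixed points, so the result is in $\cM$. Shrinking the three handles gives a two dimensional component $\cN$, consisting of tori with three marked $2$-torsion points.

Consider two parallel cylinders on a surface in $\cM$ that are not exchanged by the involution. Generic closed leaves in them project to disjoint simple curves on the sphere, and each of the three complementary regions contains a branch point. An arc between branch points in adjacent regions lifts to a closed curve that crosses one leaf once and misses the other. So the two cylinders are not $\cM$-parallel.

Thus every equivalence class is a single cylinder or a pair exchanged by the involution. Its closure is connected, since the zeros are fixed. If collapsing one class produced a point of $\cN$, all three marked points would lie in the image of this closure, and hence on one straight line in the torus. But a line contains at most two $2$-torsion points.

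\section{Cylinder degenerations}\label{S:cyl}

In this section we prove Theorem \ref{T:main}(3).

\subsection{Cylinder deformations}
Core curves of non-vertical cylinders are oriented to the right. For a core curve $\alpha$, let $\alpha^*\in H^1(X,\Sigma;\bZ)$ be the class that counts upward crossings of $\alpha$. For a collection $\cC$ of horizontal cylinders with core curves $\alpha_i$ and heights $h_i$, put $\sigma_\cC=\sum h_i\alpha_i^*$. If $\cC$ covers $X$, then $\sigma_\cC=\Im[\omega]$.

We use two known results. The first is the Cylinder Deformation Theorem \cite[Theorem 5.1]{Wr}: if $\cC$ is an equivalence class on a surface in $\cM$, then $\sigma_\cC\in T\cM$. The second is that every horocycle orbit closure in a stratum of connected surfaces contains a horizontally periodic surface \cite{SW}.

We also use two standard facts. Along a path on which only the real periods vary, horizontal cylinders persist and keep their heights. And if $X_n\to X$, then cylinders of $X$ persist on $X_n$, while cylinders of $X_n$ with heights and circumferences bounded above and below subconverge to cylinders of $X$ \cite[Lemma 2.15]{MW}.

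\begin{lem}[Flattening]\label{L:flat}
Let $Y$ be a possibly disconnected surface with periods $a+ib$. Let $\alpha_1,\ldots,\alpha_m$ be the core curves of disjoint non-vertical cylinders. Suppose that every component of $Y$ contains one of them, and that every vertical saddle connection crosses one of them.

Then $Y$ belongs to a continuous family of surfaces in its stratum with periods
$$a+i\Big(\lambda b+\sum h_j\alpha_j^*\Big),$$
defined for all $\lambda,h_j\geq0$ such that $\lambda>0$ or all $h_j>0$. When $\lambda=0$ the surface is horizontally periodic, and its horizontal cylinders have core curves $\alpha_j$ and heights $h_j$.
\end{lem}

\begin{proof}
Each cylinder or minimal component of the vertical flow is either a whole component of $Y$ or is bounded by vertical saddle connections. So it is crossed by some $\alpha_j$. It follows that every vertical leaf, including every separatrix, meets $\bigcup\alpha_j$.

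Cut $Y$ along the $\alpha_j$ and along each vertical separatrix up to its first intersection with them. The pieces are trapezoids, with top and bottom on the $\alpha_j$ and with a marked point in the interior of each vertical side. Scale each trapezoid vertically by $\lambda$, and then extend it vertically by $h_j/2$ across each side that lies on $\alpha_j$. For the stated parameters the trapezoids are nondegenerate, the marked points stay in the interiors of their sides, and the same gluings can be made. When $\lambda=0$ only the extensions remain, and they form the stated cylinders.
\end{proof}

\subsection{Choosing the boundary point}
Write $\cN=\cN^1\times\cdots\times\cN^l$ as in Theorem \ref{T:CW}. In the rest of this section all charts use a half-plane containing both $1$ and $i$. A core curve on $X$ persists on nearby surfaces in a chart, and so defines a functional on $T$.

\begin{lem}\label{L:class}
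Fix a chart at $X\in\cN$ and a horizontal cylinder $C$ in the $j$-th prime factor of $X$. There is a collection $\cD\ni C$ of horizontal cylinders on $X$ such that $\sigma_\cD\in T_X\cN$ and the core curves of $\cD$ are proportional as functionals on $T$. The collection lies in the $j$-th factor and meets every connected component of that factor.
\end{lem}

\begin{proof}
Take $\xi\in K^\circ$ and consider $X+t\xi\in\cM$ for small $t>0$. Here $C$ persists as a horizontal cylinder. Let $\cC$ be its equivalence class. The saddle connections in $E$ are horizontal, so they do not cross $\cC$. Hence
$$\sigma_\cC\in T\cap\Ann(E)=T_X\cN.$$
As $t\to0$, the heights of the cylinders in $\cC$ and the ratios of their circumferences are constant. So these cylinders converge to a collection $\cD$ on $X$, with $\sigma_\cD=\sigma_\cC$.

Prime factors can be scaled independently, so $\cD$ lies in the $j$-th factor. The class $\sigma_\cD$ is nonzero in the absolute cohomology of the connected component containing $C$, since its cup product with $\Re[\omega]$ there is the area of some cylinders. By Theorem \ref{T:CW}(2) it is nonzero on every connected component of the factor.
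\end{proof}

Call $X\in\cN$ \emph{vertically generic} if every class in $H_1(X,\Sigma;\bZ)$ that is annihilated by $\Re[\omega]$ is annihilated by all of $T_X\cN$. Such a surface has no vertical saddle connections. Any surface in $\cN$ can be made vertically generic by a small change of real periods.

\begin{prop}\label{P:point}
There is a horizontally periodic, vertically generic $X\in\cN$, a chart at $X$, and a vector $\xi\in K^\circ$ that vanishes on the core curves of all horizontal cylinders of $X$.
\end{prop}

\begin{proof}
The factors can be rotated independently, so some surfaces in $\cN$ have a horizontal cylinder in each prime factor. Among these, choose a vertically generic $X$ with as few horizontal cylinders as possible.

Fix a chart at $X$. Lemma \ref{L:class} gives collections $\cD_1,\ldots,\cD_l$, one in each factor, which together meet every connected component. Lemma \ref{L:flat} then gives a horizontally periodic surface with periods $\Re[\omega]+i\sum\sigma_{\cD_j}$, whose horizontal cylinders are $\bigcup\cD_j$. This surface lies in $\cN$ and is vertically generic. So we may assume that $X$ itself is horizontally periodic. Applying the same argument to this $X$, minimality shows that $\bigcup\cD_j$ is the set of all its horizontal cylinders.

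Let $a_j\in T_X\cN$ be the class equal to $\Re[\omega]$ on the $j$-th factor and to zero on the others. It vanishes on $E$ and on the core curves of $\cD_k$ for $k\neq j$, and it is nonzero on those of $\cD_j$. Subtracting a combination of the $a_j$ from any element of $K^\circ$, we get $\xi\in K^\circ$ that vanishes on one core curve from each $\cD_j$. The core curves of $\cD_j$ are proportional on $T$, so $\xi$ vanishes on all of them.
\end{proof}

\subsection{Cylinders crossing the vanishing cycles}

\begin{lem}\label{L:cross}
Let $Y\in\cM$. There is a collection $\cA$ of disjoint non-vertical cylinders on $Y$ such that:
\begin{enumerate}
\item $\cA$ contains all horizontal cylinders of $Y$;
\item every vertical saddle connection crosses a cylinder of $\cA$;
\item $\cA$ is partitioned into groups of $\cM$-parallel cylinders, and for each group some positive combination of the classes $\alpha^*$ of its cylinders lies in $T_Y\cM$.
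\end{enumerate}
\end{lem}

\begin{proof}
Let $u_s$ denote the horocycle flow. Choose $s_k$ so that $u_{s_k}Y$ converges to a horizontally periodic $W\in\cM$. For large $k$ the horizontal cylinders of $W$ persist on $u_{s_k}Y$. Pull them back to a collection $\cA_k$ of disjoint cylinders on $Y$.

The horizontal cylinders of $Y$ keep their size under $u_s$, so they subconverge to cylinders of $W$. This gives (1) along a subsequence. The Cylinder Deformation Theorem at $W$, followed by parallel transport, gives (3). The cylinders in each group are parallel on $Y$, so reorienting them to the right changes at most an overall sign.

The imaginary periods of the core curves of $\cA_k$ tend to zero, since $u_s$ does not change them. Their lengths on the fixed surface $Y$ are bounded below. So their slopes tend to zero. Also, the area not covered by $\cA_k$ tends to zero.

Given one of the finitely many vertical saddle connections $\gamma$, choose a disk about its midpoint so small that every line of slope between $-1$ and $1$ meeting the disk crosses $\gamma$. For large $k$ some cylinder of $\cA_k$ meets this disk. This gives (2).
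\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}(3)]
Take $X$, the chart and $\xi$ from Proposition \ref{P:point}. Let $a+ib$ be the periods of $X$ and let $\cD$ be its set of horizontal cylinders, so $b=\sigma_\cD$. Fix a small $t_0>0$ and put $Y=X+it_0\xi\in\cM$. On $Y$, the cylinders of $\cD$ persist and are horizontal, and the saddle connections in $E$ are vertical. Let $\cA\supset\cD$ be given by Lemma \ref{L:cross}.

Choose groups of $\cA$ one at a time, with classes $\zeta_1,\zeta_2,\ldots\in T_\bR$ as in Lemma \ref{L:cross}(3). We require the $j$-th group to be crossed by a vertical saddle connection $\gamma_j$ that crosses no earlier group. Stop after $m$ steps, when every vertical saddle connection crosses a chosen group.

The matrix $(\zeta_j(\gamma_k))$ is triangular with nonzero diagonal, so the $\gamma_k$ are independent functionals on $T$. Each is annihilated by $a$, and hence by $T_X\cN$, since $X$ is vertically generic. Therefore $m\leq c$. Put $\zeta=\zeta_1+\cdots+\zeta_m$. It is positive on every upward vertical saddle connection, so $\zeta\in K^\circ$.

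We claim that $X+it\zeta$ is the required path. For small $\e>0$ let
$$\Delta=([0,t_0]\times[0,\e])\setminus\{(0,0)\}.$$
There are two continuous families of surfaces over $(s,t)\in\Delta$ with periods $a+i(b+s\xi+t\zeta)$. One is given by the chart. The other is given by Lemma \ref{L:flat}, applied on $Y$ to the union of $\cD$ and the chosen groups. Indeed, with $\lambda=s/t_0$,
$$b+s\xi+t\zeta=\lambda(b+t_0\xi)+(1-\lambda)\sigma_\cD+t\zeta,$$
and when $\lambda=0$ all the weights are positive.

Both families equal $Y$ at $(t_0,0)$. Periods are local coordinates and $\Delta$ is connected, so the families coincide. Taking $s=0$, we find that $X+it\zeta$ is horizontally periodic, with cylinder heights given by the coefficients of $\sigma_\cD+t\zeta$. As $t\to0$, only the heights in the $m\leq c$ chosen groups change.
\end{proof}

\section{The Lefschetz Theorem}\label{S:Lef}

Let $\cM^\circ\subset\cM$ be the open set of surfaces with no horizontal saddle connection of length at most $2$. Multiplication by a real number $s\geq1$ preserves $\cM^\circ$, and for large $s$ it carries any given compact subset of $\cM$ into $\cM^\circ$. So the inclusion $\cM^\circ\to\cM$ is a homotopy equivalence.

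\subsection{A canonical decomposition}
Let $X$ have no horizontal saddle connection of length at most $2$. From each point of $\Sigma$, draw a closed segment of length $1$ in every horizontal direction. We call these segments \emph{prongs} and their far endpoints \emph{tips}. Their union $I$ consists of disjoint trees, each containing one point of $\Sigma$. In particular $H_1(X,I)=H_1(X,\Sigma)$. Let $\Lambda$ be the union of $\Sigma$ and the tips.

From each point of $\Lambda$, draw a segment in every vertical direction until it next meets $I$. This always happens: a vertical ray either ends in $\Sigma$, or closes up, or is dense in a minimal component, and every minimal component contains part of a prong. Let $J$ be the set of these segments.

The prongs and the segments in $J$ cut $X$ into rectangles and annuli. The top and bottom of each rectangle lie on prongs. The annuli are the middle parts of the vertical cylinders of width greater than $2$.

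The \emph{type} of $X$ records the combinatorics of this decomposition: the cyclic order of the prongs, the order of the rectangles along each side of each prong, and the order of the segments of $J$ along each vertical side of each piece. It does not record how the subdivisions of the two sides of a prong interlace. A \emph{cell} is the set of marked surfaces with a given type and a given isotopy class of decomposition.

\begin{lem}\label{L:cell}
Let $\alpha_1,\ldots,\alpha_m$ be the core curves of the annuli of a cell.
\begin{enumerate}
\item Periods map the cell homeomorphically onto $P+iQ$. Here $Q$ is a convex open subset of $H^1(X,\Sigma;\bR)$, and $P$ is a convex open subset of an affine subspace whose direction contains every $\alpha_j^*$.
\item The Dehn twists in the $\alpha_j$ generate a finite index subgroup of the stabilizer of the cell in the mapping class group.
\end{enumerate}
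\end{lem}

\begin{proof}
A surface in the cell is given by horizontal data and vertical data, which can be chosen independently.

The horizontal data are the widths of the pieces. These are positive, and are subject only to the condition that they sum to $1$ along each side of each prong. The real periods are affine functions of the widths. Conversely, each width is a real period plus a constant, because each vertical side of a piece contains a point of $\Lambda$. This gives $P$. Changing the width of the $j$-th annulus adds a multiple of $\alpha_j^*$.

The vertical data are the lengths of the segments in $J$ and a real twist parameter for each annulus. They are the values of $b=\Im[\omega]$ on classes that generate $H_1(X,I)$. The two vertical sides of a piece are homologous in this group, so any class $b$ assigns them equal length. Hence $Q$ is the set of all $b$ that are positive on the upward oriented segments of $J$.

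For (2), contract each tree of $I$ to its marked point. Then $J$ becomes a system of arcs whose complementary regions are disks and the given annuli. A mapping class that fixes each oriented arc is a product of twists in the annuli.
\end{proof}

Call a vertical cylinder \emph{wide} if its width is at least $2$. A \emph{connection} is a vertical segment with endpoints in $\Lambda$, whose interior is embedded and meets $I$ only in tips. Let $w(X)$ be the number of wide cylinders and $k(X)$ the number of connections. Both are bounded on the stratum, and both are determined by the type.

\begin{lem}\label{L:filter}
The function $w$ is upper semicontinuous. On each level set of $w$, the function $k$ is upper semicontinuous. On each level set of $(w,k)$, the cell is locally constant.
\end{lem}

\begin{proof}
Let $X_n\to X$ in the stratum. Wide cylinders on $X_n$ have bounded circumference, since area is bounded. So they subconverge to distinct wide cylinders of $X$. This proves the first claim.

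Now suppose $w(X_n)=w(X)$, so that all wide cylinders of $X$ remain vertical on $X_n$. We claim that connections on $X_n$ have bounded length. Otherwise, a limit of them would be an infinite vertical trajectory on $X$ that meets $I$ only in tips. (It cannot pass through $\Sigma$, since there are prongs on both sides.) Such a trajectory is a closed leaf of a wide cylinder. The connections would then lie on closed leaves of the corresponding cylinders of $X_n$, and so would have bounded length.

It follows that connections on $X_n$ subconverge to connections on $X$. Distinct connections have distinct limits, since the points of $\Lambda$ stay a definite distance apart. This proves the second claim.

If also $k(X_n)=k(X)$, then every connection on $X$ persists on $X_n$ for large $n$. Each segment of $J$ is either a connection or ends at an interior point of a prong, and the latter condition is stable. So all segments of $J$ persist, in the same order along each side of each prong. This proves the third claim.
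\end{proof}

\subsection{Vanishing on each piece}

\begin{lem}\label{L:piece}
Let $Z$ be a connected component of a level set of $(w,k)$ in $\cM^\circ$. Then $H^q_c(Z;A)=0$ for all $q<d$ and all local systems $A$.
\end{lem}

\begin{proof}
Let $\widetilde Z$ be a component of the cover of $Z$ obtained by adding markings, and let $T$ be the tangent space of $\cM$ along it. By Lemma \ref{L:filter}, $\widetilde Z$ maps into a single cell. By properness and convexity, it maps homeomorphically onto
$$(P\cap T_\bR)+i(Q\cap T_\bR).$$
So $Z$ is an aspherical manifold of real dimension $p+d$, where $p=\dim(P\cap T_\bR)$. By Lemma \ref{L:cell}(2), its fundamental group $\Gamma$ has a finite index subgroup $\bZ^r$ consisting of multitwists in the $\alpha_j$.

We claim that $r\leq p$. Fix $b\in Q\cap T_\bR$. A multitwist with exponents $n_j$ changes $b$ by $\pm\sum n_jb(\alpha_j)\alpha_j^*$. If the multitwist is in $\Gamma$ it preserves $T$, so this vector lies in $T_\bR$. The numbers $b(\alpha_j)$ are nonzero, and the $\alpha_j^*$ are independent, as one sees by evaluating them on saddle connections crossing the cylinders. So $T_\bR$ meets the span of the $\alpha_j^*$ in dimension at least $r$. Lemma \ref{L:cell}(1) now gives the claim.

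The group $\Gamma$ is torsion free, being the fundamental group of an aspherical manifold. So it has cohomological dimension $r$. By Poincar\'e duality, $H^q_c(Z;A)$ is a homology group of $\Gamma$, with twisted coefficients, in degree $p+d-q$. When $q<d$ this degree exceeds $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Lef}]
By Lemma \ref{L:filter}, $\cM^\circ$ has a finite filtration by closed sets whose successive differences are the level sets of $(w,k)$. Lemma \ref{L:piece} and the long exact sequence of a closed subset give $H^q_c(\cM^\circ;A)=0$ for $q<d$. Since $\cM^\circ$ is an oriented manifold of dimension $2d$, Poincar\'e duality gives
$$H_k(\cM;A)=H_k(\cM^\circ;A)=0\quad\text{for }k>d.$$

Now let $A$ be a local system on $\bP\cM$, and let $k$ be the largest degree with $H_k(\bP\cM;A)\neq0$. The Gysin sequence of the $\bC^*$ bundle $\cM\to\bP\cM$ gives $H_{k+1}(\cM;A)\cong H_k(\bP\cM;A)$. Hence $k\leq d-1$.

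Dually, $H^q_c(\bP\cM;A)=0$ for $q<d-1$. The statement about compactifications follows from the long exact sequence of the closed subset $\overline{\bP\cM}\setminus\bP\cM$.
\end{proof}

\subsection{Ends and sharpness}

\begin{proof}[Conclusion of the proof of Corollary \ref{C:full}]
Let $d\geq3$, so $H^0_c(\bP\cM;A)$ and $H^1_c(\bP\cM;A)$ vanish for all $A$. In particular $\bP\cM$ is not compact. It is exhausted by compact sets $L$ such that no component of $U=\bP\cM\setminus L$ is relatively compact.

The vanishing of $H^1_c$ implies that any section of $A$ over $U$ agrees with a global section outside some compact set, and hence on all of $U$. Apply this to the local system of integer valued functions on the fibers of the universal cover. We find that every locally constant function on the preimage of $U$ is constant. So this preimage is connected, which means that $U$ is connected and $\pi_1(U)\to\pi_1(\bP\cM)$ is onto.

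The boundary in the full compactification is the nested intersection of the closures of the images of the sets $U$. These closures are compact and connected, so the boundary is connected.
\end{proof}

\begin{rem}\label{R:Harer}
Let $B$ be the moduli space of Riemann surfaces of genus $g\geq2$ with level $3$ structure, and let $A$ be a local system on $B$. The projectivized Hodge bundle over $B$ is a finite union of projectivized strata, all with $d\geq2g$. So its compactly supported cohomology vanishes below degree $2g-1$. By the Leray--Hirsch theorem the same is true of $B$. By duality, $H_k(B;A)=0$ for $k>(6g-6)-(2g-1)=4g-5$.

Harer \cite{Ha} showed that degree $4g-5$ is attained for some $A$. All strata other than $\cH(2g-2)$ have $d>2g$. So the bound in Theorem \ref{T:Lef} is attained by a connected component of $\cH(2g-2)$.
\end{rem}

\section{Polyhedral charts at the boundary}\label{S:basic}

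Here we prove Theorem \ref{T:chart}. After a rotation, $\fh$ is the upper half-plane. Then none of the surfaces $X$, $X_n$ has a horizontal saddle connection, so the horizontal flow is minimal on each of their connected components.

\subsection{Zippered rectangles}
Let $\tau\subset X\setminus\Sigma$ consist of one short closed vertical segment in each connected component. Choose it so that no horizontal segment joins two points of $\Sigma\cup\partial\tau$. From each point of $\Sigma\cup\partial\tau$, draw a segment in every horizontal direction until it next meets $\tau$. We call these segments \emph{edges}. They end at distinct interior points of $\tau$, which divide $\tau$ into intervals that we call \emph{gaps}.

Together, $\tau$ and the edges cut $X$ into rectangles. Each vertical side is a union of gaps. Each horizontal side contains exactly one point of $\Sigma\cup\partial\tau$ and consists of one or two edges.

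After a small adjustment of $g_n$ and $f_n$, we may assume that $\tau_n=g_n(\tau)$ is vertical, and that no horizontal segment joins two points of $\Sigma_n\cup\partial\tau_n$. Define edges, gaps and rectangles on $X_n$ in the same way.

Fix $\e>0$ small compared to the decomposition of $X$. For an edge $\sigma$ of $X$, let $\tau_\sigma$ be the interval of radius $2\e$ in $\tau$ about its endpoint. Say that an edge of $X_n$ \emph{follows} $\sigma$ if it has the same direction as $\sigma$, and its image under $f_n$ ends in $\tau_\sigma$ and is homologous to $\sigma$ relative to $\Sigma\cup\tau_\sigma$.

\begin{lem}\label{L:follow}
If $\e$ is small and $n$ is large, every edge of $X_n$ follows an edge of $X$. Every edge of $X$ is followed by at least one edge, and those starting on $\partial\tau$ are followed by exactly one.
\end{lem}

\begin{proof}
Let $B_r$ be the $r$-neighborhood of $\Sigma$, and put $\Theta_n(r)=X_n\setminus g_n(X\setminus B_r)$. Choose $\delta$ so that $B_{2\delta}$ is a union of disjoint disks that misses $\tau$ and meets the edges only in their initial segments at $\Sigma$. Take $\e\ll\delta$. For large $n$, horizontal segments of bounded length outside $\Theta_n(\e)$ are uniformly close, via $g_n$, to horizontal segments of $X$. This handles the edges starting on $\partial\tau_n$.

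An edge starting on $\Sigma_n$ begins in $\Theta_n(\e)$ and ends outside $\Theta_n(\delta)$. Consider the first time it leaves $\Theta_n(\delta)$, and the last earlier time at which it was in $\Theta_n(\e)$. From that earlier time on, it is close to a horizontal segment of $X$ leaving $B_\e$. So it runs within $2\e$ of an edge $\sigma$ until it reaches $\tau_n$. Its preceding part lies in $\Theta_n(\delta)$, which $f_n$ maps into the closure of $B_\delta$. Hence it follows $\sigma$.

Finally, suppose that no edge follows some $\sigma$ starting on $\Sigma$. Then an interval about the endpoint of $\sigma$, of length independent of $\e$, corresponds to part of a vertical side of a single rectangle of $X_n$. The leaf through the middle of this interval runs backwards along $\sigma$ to the boundary of $\Theta_n(\e)$. There the rectangle gives a lower bound on the injectivity radius that is independent of $\e$. But this point is within $2\e$ of a point outside the image of $g_n$, where the injectivity radius tends to zero. This is a contradiction.
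\end{proof}

Fix such an $n$. Call a gap of $X_n$ \emph{short} if the edges at its two ends follow the same edge of $X$. The remaining gaps correspond bijectively to the gaps of $X$.

The two edges at the ends of a short gap arrive from the same side, so the gap is an entire vertical side of a rectangle. We call this rectangle \emph{thin}. Its opposite side has the same length, so it is also a short gap. The top and bottom of a thin rectangle each contain one point of $\Sigma_n$. These points are joined inside the rectangle by a saddle connection, which we orient upwards. Let $E$ be the set of these saddle connections.

The rectangles that are not thin correspond bijectively to those of $X$, because leaves through the middle of a rectangle of $X$ persist on $X_n$.

\subsection{Varying the rectangles}
Each edge, oriented to the right, gives a class in $H_1(X_n,\Sigma_n\cup\tau_n)$. Each gap gives a class in $H_1(X_n,\Sigma_n\cup\partial\tau_n)$: orient it upwards, and extend it along the edge that ends at each of its endpoints not in $\partial\tau_n$. The class of a short gap is that of the corresponding $e\in E$. Opposite sides of any rectangle have equal classes.

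So suppose we are given
$$\bar a\in H^1(X_n,\Sigma_n\cup\tau_n;\bR)\quad\text{and}\quad\bar b\in H^1(X_n,\Sigma_n\cup\partial\tau_n;\bR),$$
with $\bar a$ positive on edges and $\bar b$ positive on gaps. Using these values as lengths, we can glue rectangles in the same pattern. We obtain a surface in the stratum of $X_n$ whose real and imaginary periods are the images of $\bar a$ and $\bar b$ in $H^1(X_n,\Sigma_n;\bR)$. Such pairs form a convex set, and $X_n$ is given by one of them.

Let $\bar a_0$ and $\bar b_0$ be the pullbacks under $f_n$ of the classes of $\Re\omega$ and $\Im\omega$. By Lemma \ref{L:follow}, $\bar a_0$ assigns to each edge the length of the edge it follows. Likewise $\bar b_0$ vanishes on short gaps, and assigns to each other gap the length of the corresponding gap of $X$. Each $e\in E$ is a vanishing cycle, since it is homotopic to a short gap together with two edges that follow the same edge of $X$.

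Both relative cohomology groups above surject onto $H^1(X_n,\Sigma_n;\bR)$. Fix linear right inverses. For $\eta$ in a small convex neighborhood $O$ of $0$ in $T$, consider
$$(\bar a,\bar b)=(\bar a_0+\Re\eta,\ \bar b_0+\Im\eta).$$
This pair is positive on all edges, and on all gaps that are not short. The thin rectangle containing $e$ has height $\Im\eta(e)$, and its two marked points are offset horizontally by $\Re\eta(e)$.

Suppose that $\eta(e)\in\fh\cup\{0\}$ for all $e\in E$. For $e\in E(\eta)$ the thin rectangle has height zero, and the edges on its top have the same lengths as the edges on its bottom. Delete this rectangle and identify those edges. Glue the remaining rectangles away from the marked points, and fill in each puncture with a marked point. This defines $X+\eta$. It has periods $[\omega]+\eta$. For $\eta=0$ we recover the edges, gaps and rectangles of $X$, so $X+0=X$.

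\begin{lem}\label{L:conv}
If $\eta_k\to\eta$ and $E(\eta_k)=E''$ for all $k$, then $X+\eta_k\to X+\eta$, and the vanishing cycles are spanned by $E(\eta)\setminus E''$.
\end{lem}

\begin{proof}
The argument is like that of \cite[Lemma 3.1]{MW}. Every unmarked point of $X+\eta$ has a Euclidean neighborhood made of pieces of rectangles. For large $k$ the corresponding pieces, with parts of the deleted thin rectangles reinserted between them, form a Euclidean region in $X+\eta_k$. All lengths converge, and the reinserted heights tend to zero. So the translations relating overlapping regions converge as well.

Patching with a partition of unity gives maps $g_k$ on any fixed compact set of unmarked points, and the pulled back differentials converge uniformly. If this compact set is the complement of the $r$-neighborhood of the marked points, then for large $k$ every point missed by $g_k$ is within $O(r)$ of a marked point. Letting $r$ tend to zero slowly proves convergence.

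Write $Y=X+\eta_k$, and let $G\subset Y$ be the union of $\Sigma_Y$ and the saddle connections in $E(\eta)\setminus E''$. Each of these cuts its thin rectangle into two halves, and each half is a thickening of an edge of $X+\eta$. So $Y\setminus G$ is identified with the complement of the marked points in $X+\eta$, compatibly with $g_k$. The collapse map on relative homology is therefore $H_1(Y,\Sigma_Y)\to H_1(Y,G)$. By the exact sequence of the triple, its kernel is spanned by $E(\eta)\setminus E''$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:chart}]
We have checked (1), and Lemma \ref{L:conv} gives continuity and (4). For $\eta=0$ and $E''=\emptyset$, the collapse map of Lemma \ref{L:conv} agrees with $f_n$ on relative homology, because both send edges and gaps to the corresponding edges and gaps of $X$. So $E$ spans $V_n$.

If $E(\eta)=\emptyset$, then the pair $(\bar a,\bar b)$ is positive on all edges and gaps. By convexity, $X+\eta$ is joined to $X_n$ by a linear path in the stratum. Since the sequence approaches $X$, we have $[\omega]\in T_X\cN\subset T$. So the periods stay in $T$ along this path, and the path stays in $\cM$. Each $e\in E$ is still a segment across its thin rectangle. This proves (2).

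If $E(\eta)=E'\neq\emptyset$, take $\xi\in K^\circ$. The surfaces $X+\eta+i\xi/k$ lie in $\cM$, have tangent space $T$, and converge to $X+\eta$ with vanishing cycles spanned by $E'$. By Theorem \ref{T:CW}(1), $X+\eta$ lies in a component with tangent space $T\cap\Ann(E')$. The $\eta'$ with $E(\eta')=E'$ form a convex open subset of this subspace, and give a linear family of surfaces through $X+\eta$ in its stratum. So they parameterize an open subset of that component. This proves (3).
\end{proof}

\end{document}
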